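# Global weak solutions of the Oldroyd-B and Hookean dumbbell models without diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the incompressible Oldroyd-B system, with the upper-convected derivative and without stress diffusion, has global distributional solutions in the energy class for arbitrarily large finite-energy data on the torus, in every dimension $d\ge2$. The solutions satisfy the energy inequality up to an arbitrarily small error. For a dense set of data, infinitely many solutions satisfy it exactly. The existence theorem carries over to the Hookean dumbbell model without centre-of-mass diffusion, to Hookean viscoelasticity, and to viscous non-resistive magnetohydrodynamics.

## 1. Introduction

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$ with $d\ge2$, and let $\nu>0$, $\gamma\ge0$. The Oldroyd-B system for the velocity $u$ and the conformation tensor $\sigma=\sigma^T\ge0$ is

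$$\partial_tu+\operatorname{div}(u\otimes u)-\nu\Delta u+\nabla p=\operatorname{div}\sigma,\qquad \operatorname{div}u=0,\tag{1.1}$$

$$\partial_t\sigma+\operatorname{div}(\sigma\otimes u)=\nabla u\,\sigma+\sigma\nabla u^T-\gamma(\sigma-I).\tag{1.2}$$

Here $(\nabla u)_{ij}=\partial_ju_i$. Smooth solutions conserve

$$\mathcal E(t)=\frac12\int\big(|u|^2+\operatorname{tr}\sigma\big)(t)+\int_0^t\!\!\int\Big(\nu|\nabla u|^2+\frac\gamma2(\operatorname{tr}\sigma-d)\Big).$$

This bounds the stress only in $L^1$. Global existence of weak solutions for large data is a long-standing open problem, even for $d=2$.

### Known results

Breit and Mensah [3] construct weak solutions for a polymer fluid interacting with an elastic shell. They assume finitely extensible springs and centre-of-mass diffusion. We work in the periodic setting and remove both assumptions.

- Without diffusion, Lions and Masmoudi [17] obtained large-data weak solutions of the corotational Oldroyd model. Masmoudi treated the FENE model [19] and related macroscopic models [18]. In these works the stress is square integrable.
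- With diffusion, large-data weak solutions of the Oldroyd-B and Hookean models are known for $d=2$ [1, 2]. For $d=3$ the known Hookean solutions carry a defect measure in the momentum equation [2, 9].
- For (1.1)–(1.2) and its deformation-gradient form, local solutions and small global solutions are known [4, 12, 13, 16].
- A 2016 preprint of Hu and Lin [14] announces large-data Leray–Hopf solutions for $\gamma=0$ in the plane, leaving $\gamma>0$ and $d=3$ open. I know of no published version, and [24] still lists the large-data problem as open.
- Convex integration has produced finite-kinetic-energy solutions of hypoviscous elastodynamics [5].

### Results

Call $(u_0,\sigma_0)$ *admissible* if $u_0\in L^2$ is divergence free, $\sigma_0\in L^1$ is symmetric and positive semidefinite, and, when $\gamma=0$, $\sigma_0\ne0$ a.e.

A *weak solution* is a pair

$$u\in C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1),\qquad 0\le\sigma\in C([0,\infty);L^1)$$

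that takes the given data and satisfies (1.1)–(1.2) in distributions on $(0,\infty)\times\mathbb T$. This includes the requirement that the pointwise products $\sigma\otimes u$ and $\nabla u\,\sigma+\sigma\nabla u^T$ be locally integrable there.

**Theorem A.** *For all admissible data and every $\varepsilon>0$ there are infinitely many global weak solutions with*

$$\mathcal E(t)\le\mathcal E(0)+\varepsilon\qquad\text{for all }t\ge0.\tag{1.3}$$

*If $u_0\in H^1\cap L^\infty$, the two products are integrable up to $t=0$.*

**Theorem B.** *For a set of admissible data that is dense in the $L^2\times L^1$ topology, there are infinitely many global weak solutions with $\mathcal E(t)\le\mathcal E(0)$ for all $t\ge0$.*

**Corollary C.** *Let $u_0\in L^2$ be divergence free and let $\varepsilon>0$.*

*(a) Let $\gamma>0$, and let $\psi_0(x,\cdot)$ be probability densities on $\mathbb R^d$ with $\iint|q|^2\psi_0<\infty$. The Hookean dumbbell model, which couples (1.1) to*

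$$\partial_t\psi+u\cdot\nabla_x\psi+\operatorname{div}_q(\nabla u\,q\,\psi)=\tfrac\gamma2\operatorname{div}_q(\nabla_q\psi+q\psi),\qquad\sigma=\int q\otimes q\,\psi\,dq,$$

*has infinitely many global distributional solutions satisfying (1.3). If $\psi_0$ has finite entropy, they satisfy the free-energy inequality with error at most $\varepsilon$.*

*(b) Let $B_0\in L^2$ be a $d\times d'$ matrix field with divergence-free columns and $B_0\ne0$ a.e. Equation (1.1), coupled to $\sigma=BB^T$ and $\partial_tB+u\cdot\nabla B=\nabla u\,B$, has infinitely many global distributional solutions with $B\in C([0,\infty);L^2)$, divergence-free columns, and (1.3) with $\gamma=0$.*

In (b), $d'=d$ gives Hookean viscoelasticity and $d'=1$ gives viscous non-resistive MHD.

I do not prove that $\varepsilon=0$ is possible for every datum, nor that these solutions are limits of a physical regularisation. In this respect Theorems A and B parallel the results of Wiedemann [23] and Székelyhidi–Wiedemann [22] for the Euler equations, where the corresponding gap has just been closed [25].

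### Method

We keep (1.2) exact and remove the error in (1.1) by convex integration. A missing stress is split into tensions along material lines, and each tension is concentrated on slabs of volume $K^{-10}$.

Inside the slabs we apply two successive fine shears, of sizes $K^3$ and $K^2$. Stretches multiply, whereas viscous costs add. We therefore create a stress of size $K^{10}$ with a velocity perturbation of $H^1$ norm only $O(K^{-2})$.

The work done by the second shear leaves an error whose power is of order one. We represent this error by contracting material lines whose total variation in time is logarithmically small. This is what makes the stretching term integrable in the limit.

The general strategy is that of De Lellis and Székelyhidi [8]. The slabs are relatives of the Mikado flows of [7] and of their concentrated versions [20]. The shears are volume-preserving laminates, as in [21]. Keeping a transport law exact by composing with volume-preserving diffeomorphisms was used for ideal MHD in [10]. The logarithmic gain is inspired by counterexamples to $L^1$ estimates [6].

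**Notation.** We write $\xi^{\otimes2}=\xi\otimes\xi$, $Du=\frac12(\nabla u+\nabla u^T)$, and $\operatorname{dev}$ for the trace-free part. Matrix norms are Frobenius norms, and compositions are taken at fixed time. If $v$ is divergence free with mean zero, then $\mathcal Rv=2D\Delta^{-1}v$ is symmetric and $\operatorname{div}\mathcal Rv=v$.

We often use the following fact. If measure-preserving maps $\phi,\phi'$ are uniformly close, then $\|g\circ\phi-g\circ\phi'\|_{L^1}$ is small, uniformly for $g$ in a compact subset of $L^1$.

## 2. States and fibres

A *state* consists of the following objects.

1. A divergence-free $u\in C([0,1];L^2)\cap L^2(0,1;H^1)$, smooth for $t>0$, with $\int_0^1\|Du\|_\infty<\infty$. With it comes a smooth family $X_t$, $0<t\le1$, of orientation- and volume-preserving diffeomorphisms with $\partial_tX=u\circ X$. We put $F=\nabla_yX$ and $A=\partial_tF\,F^{-1}=\nabla u\circ X$.

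2. A field $0\le\Sigma\in C([0,1];L^1)$ which, for a.e. label $y$, is nonzero for $t>0$ and solves
$$\partial_t\Sigma=A\Sigma+\Sigma A^T-\gamma(\Sigma-I).\tag{2.1}$$

3. A symmetric $T$, smooth for $t>0$, such that (1.1) holds with $T$ in place of $\sigma$.

The flow is uniformly bi-Lipschitz, because $|Du|$ controls the rate of change of distances. Also $\|u\|_\infty\le C(\|u\|_2+\|Du\|_\infty)$. Hence $X^{\pm1}$ extend continuously to $t=0$.

The stress of the state is $\sigma=\Sigma\circ X^{-1}$, and its *residual* is

$$R=T\circ X-\Sigma.$$

We write $\hat S=F^{-1}SF^{-T}$ for any matrix field $S$. With $F(t,s)=F(t)F(s)^{-1}$, equation (2.1) gives

$$\Sigma(t)=e^{-\gamma(t-\tau)}F(t,\tau)\Sigma(\tau)F(t,\tau)^T+\gamma\int_\tau^te^{-\gamma(t-s)}F(t,s)F(t,s)^T\,ds.\tag{2.2}$$

For scalar or symmetric fields $S(t,y)$, absolutely continuous in $t$, set

$$\|S\|_{(t)}=\int_t^1\!\!\int|\partial_sS|\,dy\,ds,\qquad\|S\|=\|S\|_{(0)},$$

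$$f_S(y)=\int_0^1\big(|\partial_tS|+|A||S|\big)dt,\qquad N(S)=\int f_S\,dy.$$

Let $\mathcal B$ be the space of fields with $\|S\|<\infty$ that vanish on $[0,\tau]\times\mathbb T$ for some $\tau>0$. For fixed $\tau$, the norms $N$ and $\|\cdot\|$ are equivalent. Both dominate $\sup_t\|S(t)\|_{L^1}$.

A *fibre* is a field $P=a\,(F\zeta)^{\otimes2}$, where $0\le a\in\mathcal B$ is scalar and $\zeta=\zeta(y)$ is a bounded measurable vector field. The *cost* of $S\in\mathcal B$ is

$$[S]=\inf\Big\{\sum_j\|P_j\|+N\Big(S+pI-\sum_jP_j\Big)\Big\},$$

where the infimum is over finite families of fibres and scalars $p\in\mathcal B$. The cost is sublinear, and $\|\operatorname{dev}S\|\le[S]\le N(S)$.

Suppose a second state, denoted by primes, has $F'=F$ for all $y\notin U$. Multiplying decompositions by $1_{U^c}$ gives

$$[S]'\le[S]+N'(1_US),\qquad N'(1_US)\le\int_Uf_S\,\big(1+\sup_t|A'-A|\big)\,dy.\tag{2.3}$$

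**Lemma 2.1.** *Let $S\in\mathcal B$ and $\delta>0$. There are finitely many fibres $P_j$ and $p\in\mathcal B$ with $N(S+pI-\sum P_j)\le\delta$. They can be chosen to satisfy any one of the following:*

*(i) $\sum\|P_j\|\le C_dN(S)$, and $\sum\operatorname{tr}P_j\le C_d|S|$ pointwise;*

*(ii) $\sum\|P_j\|\le C_d[S]+\delta$;*

*(iii) $p=0$, provided $S\ge0$.*

*Proof.* For a unit vector $k$, put $e=Fk/|Fk|$ and

$$P_k=\tfrac{d(d+2)}2\,\big(|S|+e\cdot Se\big)\,|Fk|^{-d}\,e^{\otimes2}.$$

This is a fibre. The map $k\mapsto e$ of the sphere has Jacobian $|Fk|^{-d}$. The spherical mean of $(e\cdot Se)e^{\otimes2}$ is $(2S+\operatorname{tr}S\,I)/(d(d+2))$. So the mean of $P_k$ over $k$ has the form $S+pI$. Moreover,

$$|P_k|\le C_d|S||Fk|^{-d},\qquad|\partial_tP_k|\le C_d\big(|\partial_tS|+|A||S|\big)|Fk|^{-d}.$$

The map $k\mapsto P_k$ is $N$-continuous. Riemann sums for the mean of $|Fk|^{-d}$ tend to $1$ uniformly on $[\tau,1]\times\mathbb T$. A fine Riemann sum therefore proves (i).

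For (ii), apply (i) to the remainder in an almost optimal decomposition.

For (iii), approximate $\hat S$ in $\|\cdot\|$ by its piecewise linear interpolant in time, $\sum_i\lambda_i(t)\hat S(t_i,y)$, where $\lambda_i\ge0$. Write $\hat S(t_i,y)$ as the sum of the tensor squares of the columns of its square root, and normalise those columns. ∎

## 3. Turning fibres into polymer stress

**Proposition 3.1.** *Let a state, fibres $P_1,\dots,P_J$ with sum $P$, a function $0\le f\in L^1(\mathbb T)$ and $\varepsilon>0$ be given. There are a new state, equal to the old one for small $t$, and a measurable set $U$ with the following properties.*

*(a) $(X',F',\Sigma')=(X,F,\Sigma)$ for $y\notin U$, and $\int_U(1+f)(1+\sup_t|A'-A|)\,dy\le\varepsilon$.*

*(b) $(X')^{\pm1}$ is uniformly within $\varepsilon$ of $X^{\pm1}$, and $\sup_t\|u'-u\|_{H^1\cap L^\infty}\le\varepsilon$.*

*(c) For every $t\in[0,1]$,*

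$$\|\Sigma'-\Sigma\|_{(t)}\le\sum_j\|P_j\|_{(t)}+\varepsilon,$$

$$\int|\Sigma'-\Sigma|(t)\le\int\operatorname{tr}P(t)+\varepsilon,\qquad\Big|\int\operatorname{tr}(\Sigma'-\Sigma-P)(t)\Big|\le\varepsilon.$$

*(d) $[R'-R+P]'\le\varepsilon$.*

The proof uses the following shear flows.

**Lemma 3.2.** *Let $k\perp n$ be unit vectors. Let $c\ge0$ be bounded, measurable and zero outside an open set $U$. There are divergence-free $v_j\in C_c^\infty(U\cap(0,1)^d)$, with flows $\Phi^j_s$, and functions $c_j$, such that:*

- *$v_j\to0$ uniformly;*
- *$|c_j|\le\|c\|_\infty$, and $|c_j|\to c$ in measure;*
- *$\nabla\Phi^j_s-(I+s\,c_j\,k\otimes n)\to0$, together with two $s$-derivatives, uniformly in $y$ and for bounded $s$.*

*Proof.* Let $\chi\in C_c^\infty(U\cap(0,1)^d)$ approximate $c$ in measure, with $0\le\chi\le\|c\|_\infty$. Let $\Psi$ be smooth and periodic, with $|\Psi''|\le1$ and with $|\Psi''|=1$ outside a small set. Put

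$$\omega=\lambda^{-2}\chi\,\Psi(\lambda n\cdot y),\qquad v=k\,\partial_n\omega-n\,\partial_k\omega.$$

Then $\operatorname{div}v=0$. As $\lambda\to\infty$,

$$v=O(\lambda^{-1}),\qquad n\cdot v=O(\lambda^{-2}),\qquad\nabla v=\chi\Psi''(\lambda n\cdot y)\,k\otimes n+O(\lambda^{-1}).$$

The first two bounds give $(v\cdot\nabla)\nabla v=O(\lambda^{-1})$. Thus $\nabla v\circ\Phi_s-\nabla v\to0$ with one $s$-derivative. Now use $\partial_s\nabla\Phi_s=(\nabla v\circ\Phi_s)\nabla\Phi_s$ and $(k\otimes n)^2=0$, and take a diagonal sequence. ∎

### Proof of Proposition 3.1

**Step 0. Reduction.** Call a fibre *elementary* if

$$P=b(t)^2\,1_G(y)\,(Fk)^{\otimes2},$$

where $|k|=1$, the function $b\ge0$ is smooth and vanishes on $[0,3\tau]$ for some $\tau\in(0,\frac14)$, and both $|\hat\Sigma(\tau)|$ and $(k\cdot\hat\Sigma(\tau)k)^{-1}$ are bounded on $G$.

Every fibre vanishing for $t\le4\tau$ is an $N$-limit of finite sums of elementary fibres with disjoint sets $G$. To see this, approximate $y\mapsto(a(\cdot,y),\zeta(y))$ by simple functions, and each time profile by some $b^2$. Since $0\ne\hat\Sigma(\tau)\ge0$, Fubini's theorem shows that almost every direction $k$ satisfies $k\cdot\hat\Sigma(\tau)k>0$ a.e. Perturb the directions to have this property and shrink the sets $G$ slightly.

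The norms $\|\cdot\|_{(t)}$ add over disjoint sets. An approximation error $E$ is handled by adding $f_E$ to $f$ and using (2.3). So we may assume that all $P_j$ are elementary.

We may also assume $J=1$, by induction. First treat $P_1$ with the weight $f+\sum_jf_{P_j}$, obtaining a primed state and a set $U_1$. The fields $1_{U_1^c}P_j$, $j\ge2$, are elementary fibres for the new state. By (d) and (2.3), the field

$$E=R'-R+P_1+1_{U_1}\sum_{j\ge2}P_j$$

has small cost, and its last term has small norm. Treat the remaining fibres with the weight $(1+f)(1+\sup_t|A'-A|)+f'_E$, and apply (2.3) to $E$.

Now fix one elementary fibre $P$ and a unit vector $n\perp k$. We choose parameters in the following order: $\delta\in(0,\frac12)$ small, $K$ large, $\theta$ small, and finally $j$ large. Constants $C$ are independent of all four, and $C_\delta$ may depend on $\delta$. The symbol $o(1)$ refers to $j\to\infty$. We write $O(K^a)$ for a quantity bounded, together with its first $t$-derivative, by $CK^a$.

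**Step 1. Concentration on slabs.** We find $U_0\subset G$, an open set $U\supset U_0$, and a smooth symmetric divergence-free field $Z$, zero for $t\le3\tau$, such that

$$\|Z\circ X+P-K^{10}1_{U_0}P\|\le\theta,\qquad\int_U(1+f)\le CK^{-10},\tag{3.1}$$

$$\Big|\int(K^{10}1_{U_0}-1_G)\,\phi\Big|\le\theta\quad\text{for }\phi=\operatorname{tr}P(t,\cdot)\text{ and }\phi=\int_t^1|\partial_sP|\,ds,\quad t\in[0,1].\tag{3.2}$$

Take $U_0=\{y\in G\cap(0,1)^d:\lambda n\cdot y\in[0,K^{-10}]+\mathbb Z\}$. As $\lambda\to\infty$, $K^{10}1_{U_0}$ tends weakly-$*$ to $1_G$. The functions $\phi$ form a compact subset of $L^1$. This gives (3.2) and, by outer regularity, the set $U$.

Let $\chi\in C_c^\infty((0,1)^d)$ approximate $1_G$ in $L^1$, with $0\le\chi\le1$. Let $\Psi$ be smooth and $1$-periodic, with $\Psi''$ close to $K^{10}1_{[0,K^{-10}]}-1$ in $L^1(0,1)$. Define $\omega$, $W$ and $Z$ by

$$\omega\circ X=\lambda^{-2}b^2\chi\,\Psi(\lambda n\cdot y),\qquad W\circ X=Fk\otimes Fn-Fn\otimes Fk,$$

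$$Z_{il}=\sum_{r,s}\partial_r\partial_s(\omega W_{ir}W_{ls}).$$

The field $Z$ is symmetric, and it is divergence free because $W$ is antisymmetric. The $x$-gradient of $n\cdot y$ is $F^{-T}n$, and $(W\circ X)F^{-T}n=Fk$. Hence

$$Z\circ X=b^2\chi\,\Psi''(\lambda n\cdot y)(Fk)^{\otimes2}+O(\lambda^{-1}).$$

The error estimate survives a $t$-derivative, since the phase does not depend on $t$. This proves (3.1) for large $\lambda$.

**Step 2. The new flow.** Let $\eta$ be smooth, with $\eta=0$ on $[0,\tau]$ and $\eta=1$ on $[2\tau,1]$. Put

$$g=K^3\eta,\qquad h=K^2\sqrt{1-\delta}\;e^{\gamma t/2}b,$$

$$m(y)=e^{\gamma\tau}\,k\cdot\hat\Sigma(\tau)k+\gamma\int_\tau^{2\tau}e^{\gamma s}(1-\eta(s))^2\,k\cdot\hat I(s)k\,ds.$$

On $G$, the function $m$ is bounded above and away from zero.

Apply Lemma 3.2 twice. Use $c=1_{U_0}m^{-1/2}$, with $k$ and $n$ interchanged, to obtain $v_j,\Phi^j,c_j$. Use $c=1_{U_0}$ to obtain $\bar v_j,\bar\Phi^j,\bar c_j$. Set

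$$Y_t=\bar\Phi^j_{h(t)}\circ\Phi^j_{g(t)},\qquad X'_t=X_t\circ Y_t.$$

Let $\Sigma'$ solve (2.1) for this flow, with $\Sigma'=\Sigma$ for $t\le\tau$. Nothing changes for $y\notin U$. The maps $Y$ tend uniformly to the identity, together with two $t$-derivatives.

The functions $\dot g$ and $h$ have disjoint supports, and $F'=(F\circ Y)\nabla Y$. Lemma 3.2 therefore gives, uniformly and with one $t$-derivative,

$$A'-A=F\big(\dot g\,c_j\,n\otimes k+\dot h\,(\bar c_j\circ\Phi^j_{K^3})\,k\otimes n\big)F^{-1}+o(1).$$

In particular, for large $j$,

$$A'-A=O(K^3)\ \text{on }[\tau,2\tau],\qquad A'-A=O(K^2)\ \text{on }[2\tau,1].\tag{3.3}$$

With (3.1), this proves (a) for large $K$.

Let $s_1(y),s_2(y)\in\{\pm1\}$ be the signs of $c_j$ and $\bar c_j\circ\Phi^j_{K^3}$, and put $\tilde k=s_2k$. Define $H=I$ off $U_0$, and

$$H=(I+h\,\tilde k\otimes n)(I+s_1m^{-1/2}g\;n\otimes k)\quad\text{on }U_0.$$

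Then

$$\|F'(\cdot,y)-FH(\cdot,y)\|_{C^1[\tau,1]}\to0\quad\text{boundedly and in measure}.\tag{3.4}$$

**Step 3. The momentum equation.** The perturbation $w=u'-u$ is given by $w\circ X=FV$, where $V=\dot g\,v_j+\dot h\,\bar v_j$. It is divergence free. It has mean zero, because $V$ is divergence free and compactly supported in $(0,1)^d$, so that $\int(V\cdot\nabla)X\,dy=0$ for a lift of $X$.

Write $D_t=\partial_t+u\cdot\nabla$. The fields $w$, $D_tw$ and $D_t^2w$ tend to zero uniformly. Also $\nabla w\circ X'=A'-\nabla u\circ X'$ vanishes off $U$ and is $O(K^3)$. Thus

$$\sup_t\|\nabla w\|_2\le CK^{-2},\qquad N'(Dw\circ X')\le CK^{-4},$$

and (b) follows. Define

$$T_w=\mathcal R\partial_tw+w\otimes u+u\otimes w+w\otimes w,\qquad T'=T+Z+T_w-2\nu Dw.$$

Then $(u',T')$ solves (1.1), so we have a state.

The identities

$$\partial_tw=D_tw-u\cdot\nabla w,\qquad\partial_t^2w=D_t^2w-\operatorname{div}\big(D_tw\otimes u+\partial_t(w\otimes u)\big)$$

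give $\|\partial_tw\|_2+\|\partial_t^2w\|_{H^{-1}}\le CK^{-2}$ for large $j$. Since $u'$ is bounded in $H^1\cap L^\infty$ on $[\tau,1]$,

$$N'(T_w\circ X')\le C\|T_w\|_{H^1((\tau,1)\times\mathbb T)}\le CK^{-2}.$$

The field $T+Z$ is smooth and independent of $j$, so $N'((T+Z)\circ X'-(T+Z)\circ X)=o(1)$. Using (3.1) and (3.3), we obtain

$$N'\Big(R'-R+P-K^{10}1_{U_0}P+(\Sigma'-\Sigma)\Big)\le CK^{-2}+CK^3\theta+o(1).\tag{3.5}$$

**Step 4. The new stress.** Define $\Sigma^H$ by (2.2), with $FH$ in place of $F$, and put $\Sigma^H=\Sigma$ for $t\le\tau$. By (3.4) and dominated convergence, $\|\Sigma'-\Sigma^H\|=o(1)$. Off $U_0$ we have $\Sigma^H=\Sigma$. On $U_0$,

$$H(t)H(s)^{-1}=\begin{cases}O(K^3),&\tau\le s\le t\le2\tau,\\ s_1m^{-1/2}K^3(1-\eta(s))\,(n+h(t)\tilde k)\otimes k+O(K^2),&\tau\le s\le2\tau\le t,\\ O(K^2),&2\tau\le s\le t.\end{cases}$$

Insert this in (2.2) and use the definition of $m$. With hats still referring to $F$, we find $\hat\Sigma^H=O(K^6)$ on $[\tau,2\tau]$, and

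$$\hat\Sigma^H=e^{-\gamma t}K^6(n+h\tilde k)^{\otimes2}+O(K^7)\quad\text{on }[2\tau,1].$$

Put $\alpha=e^{-\gamma t}K^6h\ge0$, so that $\alpha=O(K^8)$. On $U_0$ we then have

$$\hat\Sigma^H-\hat\Sigma=(1-\delta)K^{10}b^2k^{\otimes2}+\alpha(\tilde k\otimes n+n\otimes\tilde k)+E.\tag{3.6}$$

Here $E=0$ for $t\le\tau$, $E=O(K^6)$ on $[\tau,2\tau]$, and $E=O(K^7)$ on $[2\tau,1]$. It follows that

$$\|\Sigma'-\Sigma-(1-\delta)K^{10}1_{U_0}P\|\le CK^{-2}+o(1).$$

Together with (3.2), this proves (c).

By (3.3), $|A'||E|\le CK^9$ at all times. Hence $N'(1_{U_0}FEF^T)\le C/K$. Combining (3.5) and (3.6) gives

$$[R'-R+P]'\le[1_{U_0}F\Gamma F^T]'+C/K+CK^3\theta+o(1),\tag{3.7}$$

where

$$\Gamma=\delta K^{10}b^2k^{\otimes2}-\alpha(\tilde k\otimes n+n\otimes\tilde k).$$

**Step 5. The logarithmic gain.** The $N'$-norm of the remaining term is of order one. We show that its cost is small.

Choose $0\le\rho\in C_c^\infty(0,\infty)$ such that, with $M(x)=\rho(x)(n-x\tilde k)^{\otimes2}$,

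$$\int x\rho=1,\qquad\rho_0:=\int\rho\le\delta,\qquad\int|M'|\le\delta.$$

For example, take $\rho=c\,x^{-2}\beta(x)$, where $\beta$ increases from $0$ to $1$ on $[1,2]$, equals $1$ on $[2,\ell]$, and decreases to $0$ on $[\ell,\ell+1]$. The normalisation forces $c\le1/\log(\ell/2)$. We have $\rho_0\le c$, and each of $\rho$, $x\rho$, $x^2\rho$ has total variation at most $3c$. So a large $\ell$ suffices.

Put $\rho_2=\int x^2\rho$ and $a=\delta K^{10}b^2-\rho_2\alpha$. Then

$$\Gamma=\alpha\int_{\mathbb R}M(s-h(t))\,ds+a^+k^{\otimes2}-\big(a^-k^{\otimes2}+\rho_0\alpha\,n^{\otimes2}\big).\tag{3.8}$$

The first two terms consist of tensions along material lines. Indeed, let $\zeta_s=H(2\tau)^{-1}(n-s\tilde k)$ and $\zeta_*=H(2\tau)^{-1}k$. On $U_0$, for $t\ge2\tau$,

$$H\zeta_s=n-(s-h)\tilde k,\qquad H\zeta_*=k.$$

The fields

$$Q_s=1_{U_0}\,\alpha\,\rho(s-h)\,(F'\zeta_s)^{\otimes2},\qquad Q_*=1_{U_0}\,a^+(F'\zeta_*)^{\otimes2}$$

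are fibres for the new state. By (3.4), they differ from $1_{U_0}\alpha FM(s-h)F^T$ and $1_{U_0}a^+(Fk)^{\otimes2}$ by $o(1)$ in $N'$, uniformly in $s$. Only a bounded range of $s$ contributes.

Approximating the $s$-integral by Riemann sums, and using $|U_0|\le CK^{-10}$, we get

$$\begin{aligned}\Big[\int Q_s\,ds\Big]'&\le\int\|Q_s\|\,ds\\&\le CK^{-10}\Big(\sup|\alpha\dot h|\int|M'|+\sup(\alpha+|\dot\alpha|)\int|M|\Big)+o(1)\\&\le C\delta+C_\delta K^{-2}+o(1).\end{aligned}$$

Next, $|a|+|\dot a|\le C\delta K^{10}+C_\delta K^8$, so $\|Q_*\|$ obeys the same bound.

Finally, $\rho_2\alpha\le C_\delta K^8b$, so Young's inequality gives $a^-\le C_\delta K^6$. The last bracket in (3.8) is supported where $|A'|\le CK^2$. Its contribution to $N'$ is therefore at most $C\delta+C_\delta K^{-2}$.

Thus the right side of (3.7) is at most $C\delta+C_\delta/K+CK^3\theta+o(1)$. This proves (d). ∎

## 4. From states to solutions

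A *positive residual* of a state is a field $\Pi(t,y)\ge0$ such that:

- $\operatorname{dev}\Pi=\operatorname{dev}R$;
- $\chi\Pi\in\mathcal B$ for every smooth $\chi(t)$ vanishing near $0$;
- $r(t):=\int\operatorname{tr}\Pi(t)\to0$ as $t\to0$.

**Proposition 4.1.** *Let a state with a positive residual be given, and let $\varepsilon>0$. There is a weak solution $(u^*,\sigma^*)$ on $[0,1]$, with the same initial data, such that for all $t$*

$$\|u^*-u\|_{H^1\cap L^\infty}\le\varepsilon,\qquad\|\sigma^*-\sigma\|_{L^1}\le r+\varepsilon,\qquad\Big|\int\operatorname{tr}(\sigma^*-\sigma)-r\Big|\le\varepsilon.\tag{4.1}$$

*It has a continuous flow $X^*$ of measure-preserving homeomorphisms. For a.e. label, $\sigma^*\circ X^*$ is nonzero for $t>0$ and solves (2.1) with $A=\nabla u^*\circ X^*$. If $u$ is bounded and $N(\Pi)+\|\Sigma\|<\infty$, the products in (1.2) belong to $L^1((0,1)\times\mathbb T)$.*

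*Proof.* Let $\varepsilon_q=2^{-q}\varepsilon_0$, with $\varepsilon_0$ small. Choose times $1>t_2>t_3>\dots\to0$ with $r\le\varepsilon_q$ on $[0,t_q]$.

Put $\beta_0=0$. For $q\ge1$, let $\beta_q$ be smooth and nondecreasing, equal to $0$ on $[0,t_{q+2}]$ and to $1$ on $[t_{q+1},1]$. The functions $\chi_q=\beta_q-\beta_{q-1}\ge0$ form a partition of unity on $(0,1]$. For $q\ge2$, $\chi_q$ vanishes on $[t_q,1]$.

*Iteration.* Starting from the given state, we construct states indexed by $q$ such that

$$E_q:=R_q-R_0+\beta_q\Pi\quad\text{satisfies}\quad[E_q]_q\le\varepsilon_q.$$

This holds for $q=0$. For $q=1$, decompose $\chi_1\Pi$ by Lemma 2.1(iii). For $q\ge2$, decompose $E_{q-1}$ by (ii) and $\chi_q\Pi$ by (i). In both cases we obtain

$$E_{q-1}+\chi_q\Pi=P-pI+S,\qquad N_{q-1}(S)\le\varepsilon_q/4,$$

where $P$ is a finite sum of fibres for state $q-1$.

Apply Proposition 3.1 with tolerance $\varepsilon_q/4$ and weight $f=f_S+\int_0^1|\Pi|\,dt$, obtaining state $q$ and a set $U_q$. Since $E_q=(R_q-R_{q-1}+P)-pI+S$, property (d) and (2.3) give $[E_q]_q\le\varepsilon_q$.

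*Convergence.* For $q\ge2$, property (c) and Lemma 2.1 give

$$\sup_t\|\Sigma_q-\Sigma_{q-1}\|_{L^1}+\|\Sigma_q-\Sigma_{q-1}\|_{(t_q)}\le C_d\varepsilon_q,\tag{4.2}$$

$$\|\Sigma_q-\Sigma_{q-1}\|\le C_d\varepsilon_q+C_dN_{q-1}(\chi_q\Pi).\tag{4.3}$$

By (b) and (4.2), $X_q^{\pm1}\to(X^*)^{\pm1}$ uniformly, $u_q-u\to u^*-u$ in $C([0,1];H^1\cap L^\infty)$, and $\Sigma_q\to\Sigma^*$ in $C([0,1];L^1)$. Consequently $\sigma_q\to\sigma^*:=\Sigma^*\circ(X^*)^{-1}$ in $C([0,1];L^1)$. The initial data are unchanged. For small $\varepsilon_0$, (4.1) follows from (b), from (c) at $q=1$, and from (4.2).

*The momentum equation.* We have $\operatorname{dev}R_q=\operatorname{dev}(E_q+(1-\beta_q)\Pi)$, which tends to zero in $L^\infty(0,1;L^1)$. Testing the equation for $(u_q,T_q)$ with divergence-free fields gives (1.1) in the limit.

*The stress equation.* The sets $V_q=\bigcup_{i>q}U_i$ have measure tending to zero. For $y\notin V_q$ and $i\ge q$,

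$$X^*=X_i=X_q,\qquad\Sigma^*=\Sigma_q,\qquad\nabla u_i\circ X^*=A_q.$$

Since $X^*$ preserves measure, we may let $i\to\infty$. For a.e. $y$ we conclude that $\partial_tX^*=u^*\circ X^*$ and that $\Sigma^*$ solves (2.1) with $A=\nabla u^*\circ X^*$.

By (4.2), $\partial_t\Sigma^*\in L^1((t,1)\times\mathbb T)$ for each $t>0$. By (2.1), the stretching term is integrable on the same set. The velocity is bounded there. Testing (2.1) with $\phi(t,X^*_t(y))$ and changing variables gives (1.2).

Finally, (a) and the choice of $f$ imply

$$\sum_{q\ge2}N_{q-1}(\chi_q\Pi)\le N_0(\Pi)+2\sum_q\varepsilon_q+\sum_i\iint|A_i-A_{i-1}||\Pi|\le N_0(\Pi)+C\varepsilon_0.$$

With (4.3), this proves the last assertion. ∎

## 5. A state with almost no energy excess

**Proposition 5.1.** *For admissible data and $\varepsilon>0$ there are a state with these data and a positive residual such that*

$$\mathcal E(t)+\frac12r(t)+\frac\gamma2\int_0^tr\le\mathcal E(0)+\varepsilon\qquad(0\le t\le1).\tag{5.1}$$

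*Here $\mathcal E$ is computed from the velocity and stress of the state. If $u_0\in H^1\cap L^\infty$, we may also require that $u$ be bounded and $N(\Pi)+\|\Sigma\|<\infty$.*

*Proof.* We use an auxiliary stress that is bounded in $L^1$ but dissipates $\|Du\|_\infty$.

Let $\mathcal V_L$ be the space of divergence-free trigonometric polynomials of degree at most $L$ in each variable, and let $\mathbb P_L$ be the orthogonal projection onto it. Choose an even integer $m=m(L)$ with $\|DV\|_\infty\le2\|DV\|_m$ on $\mathcal V_L$. Put

$$\Theta_L(V)=(1+\|DV\|_m^m)^{1/m-1}\,|DV|^{m-2}DV.$$

This depends smoothly on $V$, and

$$\|\Theta_L(V)\|_1\le1,\qquad\int\Theta_L(V):DV\ge\big(\tfrac12\|DV\|_\infty-1\big)^+.\tag{5.2}$$

**Step 1. An initial layer.** We first solve the Stokes system $\partial_tv-\nu\Delta v+\nabla p=\operatorname{div}S$ with $v(0)=u_0$. We want $v$ to have the regularity required of a state, and $S\in C([0,1];L^1)$ to be symmetric and smooth for $t>0$.

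If $u_0\in H^1\cap L^\infty$, take the heat flow and $S=0$.

In general, write $u_0=\sum_{j\ge1}a_jV_0^j$, with $0\le a_j\le C2^{-j}$ and with divergence-free trigonometric polynomials satisfying $\|V_0^j\|_2\le1$. Let $\mathcal J_L$ be convolution with the Fejér kernel. It contracts $L^1$, and on $\mathcal V_L$ it has an inverse $\mathcal J_L^{-1}\ge1$. For each $j$, take $L$ so large that $V_0^j\in\mathcal V_L$ and $\langle\mathcal J_L^{-1}V_0^j,V_0^j\rangle\le2$. Solve

$$\partial_tV^j=\nu\Delta V^j+\kappa_j(t)\,\mathbb P_L\operatorname{div}\mathcal J_L\Theta_L(V^j),\qquad V^j(0)=V_0^j,$$

where $0\le\kappa_j\le1$. Testing with $\mathcal J_L^{-1}V^j$ bounds $V^j$ in $L^\infty L^2\cap L^2H^1$, uniformly in $j$ and $\kappa_j$.

For $\kappa_j\equiv1$, (5.2) also gives $\int_0^1\|DV^j\|_\infty\le4$. So $\|DV^j(s_j)\|_\infty\le5j$ at some time $s_j<1/j$. Now let $\kappa_j$ drop smoothly from $1$ to $0$ in a very short interval after $s_j$. Afterwards $V^j$ solves the heat equation, so $\|DV^j\|_\infty\le6j$ for $t\ge s_j$.

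The sums $v=\sum a_jV^j$ and $S=\sum a_j\kappa_j\mathcal J_L\Theta_L(V^j)$ have the required properties. They are smooth for $t>0$ because, on any interval $[t,1]$, all but finitely many $V^j$ solve the heat equation.

Next write $\sigma_0-u_0\otimes u_0-S(0)=\sum_jM^j$, with $M^j$ smooth and symmetric and $\sum\|M^j\|_1<\infty$. Fix $\chi\in C_c^\infty([0,1))$ with $\chi(0)=1$. Let $z^j$ solve the Stokes system with zero data and stress $\chi(t/\theta_j)M^j$. Choose $\theta_j\to0$ so fast that

$$\sup_t\|z^j\|_{C^j}+\|\partial_tz^j\|_{L^1L^2}+\theta_j\|\nabla M^j\|_1\le2^{-j}.$$

Put

$$u=v+\sum_jz^j,\qquad T=u\otimes u+S+\sum_j\chi(t/\theta_j)M^j.$$

Then $T\in C([0,1];L^1)$ and $T(0)=\sigma_0$.

Let $X$ be the flow of $u$ with $X_1=\mathrm{id}$. Since $A(\cdot,y)\in L^2(0,1)$ for a.e. $y$, we can solve (2.1) with $\Sigma(0)=\sigma_0\circ X_0$. Taking traces gives $\operatorname{tr}\Sigma\le C(1+\operatorname{tr}\Sigma(0))$. We thus have a state whose residual tends to zero in $L^1$ as $t\to0$.

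If $u_0\in H^1\cap L^\infty$, then $u$ is bounded, $\nabla u\in L^1L^\infty$ and $\partial_tu\in L^1L^2$. Hence $(\partial_t+u\cdot\nabla)T\in L^1$, and $N(R)+\|\Sigma\|<\infty$.

Choose $t_0<\frac12$ such that $\|T-\sigma\|_1\le\varepsilon$ and $\mathcal E\le\mathcal E(0)+\varepsilon$ on $[0,t_0]$. We keep this state only on $[0,t_0]$.

**Step 2. A penalised Galerkin system.** On $[t_0,2]$ solve

$$\partial_tu_L=\nu\Delta u_L+\mathbb P_L\operatorname{div}\big(\sigma_L-u_L\otimes u_L+\varepsilon\Theta_L(u_L)\big),\qquad u_L(t_0)=\mathbb P_Lu(t_0).$$

Here $\sigma_L$ is obtained from $\sigma(t_0)$ by solving (2.1) along the flow of $u_L$. In Lagrangian variables this is a locally Lipschitz ODE for the velocity, the displacement and $\Sigma_L$, in $\mathcal V_L\times C(\mathbb T)\times L^1$. Its energy identity is

$$\frac d{dt}\mathcal E_L=-\varepsilon\int\Theta_L(u_L):Du_L.$$

So the solution exists on $[t_0,2]$. By (5.2), $u_L$ is bounded in $L^\infty L^2\cap L^2H^1$, $\sigma_L$ in $L^\infty L^1$, and $Du_L$ in $L^1L^\infty$.

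By the Aubin–Lions lemma, a subsequence of $u_L$ converges in $L^2_{t,x}$. The limit extends $u$ to $[0,2]$ and has $Du\in L^1L^\infty$. Let $\bar\sigma$ and $\bar\Theta$ be weak-$*$ limits of $\sigma_L$ and $\varepsilon\Theta_L(u_L)$, as bounded measure-valued functions of time. On $[0,t_0]$ set $\bar\sigma=\sigma$ and $\bar\Theta=T-\sigma$. Then $u$ solves (1.1) on $(0,2)$ with stress $\bar\sigma+\bar\Theta$, and $\bar\Theta(t)$ has mass at most $\varepsilon$.

Moreover $u\in C([0,2];L^2)$. Indeed, for spatial mollifications $u_\varrho$ the equation gives

$$\Big|\frac d{dt}\|u_\varrho\|_2^2\Big|\le C\|Du\|_\infty+2\nu\|\nabla u\|_2^2,$$

uniformly in $\varrho$. So the weakly continuous function $u$ has continuous norm.

**Step 3. The stress defect is positive.** Put $t_1=t_0/3$. Consider divergence-free fields $v_i\in L^\infty(t_1,\frac32;C^2)$ that tend to $u$ in $L^2_{t,x}$, with $Dv_i$ bounded in $L^1L^\infty$. Their flows $X_i^{t,s}$, from time $s$ to time $t$, are uniformly bi-Lipschitz. Gronwall's inequality gives

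$$\|X_i^{t,s}-X_l^{t,s}\|_1\le C\|v_i-v_l\|_{L^1_{t,x}}.$$

They therefore converge uniformly to a measure-preserving bi-Lipschitz flow $X^{t,s}$, which does not depend on the sequence. Their gradients converge weakly-$*$.

Let $\sigma_i$ be the stress generated by $v_i$ from $\sigma(t_1)$, and write $F_i^{t,s}=\nabla X_i^{t,s}$. For continuous matrix fields $\Phi$, formula (2.2) reads

$$\begin{aligned}\int\sigma_i(t):\Phi={}&e^{-\gamma(t-t_1)}\int\Phi(X_i^{t,t_1}):F_i^{t,t_1}\sigma(t_1)(F_i^{t,t_1})^T\\&+\gamma\int_{t_1}^te^{-\gamma(t-s)}\int\Phi(X_i^{t,s}):F_i^{t,s}(F_i^{t,s})^T\,dx\,ds.\end{aligned}$$

Extend $\sigma$ to $[0,\frac32]$ by the same formula for the limit flow. We draw two conclusions.

First, for $\Phi\ge0$ the integrands are convex in the gradients. Hence $\liminf\int\sigma_i(t):\Phi\ge\int\sigma(t):\Phi$. Apply this to $u_L$, extended by $u$ on $[t_1,t_0)$. By Fatou's lemma,

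$$\Lambda:=\bar\sigma-\sigma\ge0.$$

Let $\lambda(t)$ be the mass of $\operatorname{tr}\Lambda(t)$. Passing to the limit in the energy identity gives, for the pair $(u,\sigma)$,

$$\mathcal E(t)+\frac12\lambda(t)+\frac\gamma2\int_0^t\lambda\le\mathcal E(0)+\varepsilon\qquad\text{for a.e. }t\in(0,\tfrac32).\tag{5.3}$$

Second, suppose that also $\nabla v_i\to\nabla u$ in $L^2_{t,x}$. Then $\nabla v_i\circ X_i^{t,t_1}$ converges in $L^2_{t,y}$. By continuous dependence for linear ODEs, the matrices $F_i^{t,t_1}$ and their inverses converge boundedly and in measure, uniformly in $t$. By (2.2), $\sigma_i\to\sigma$ in $C([t_1,\frac32];L^1)$.

**Step 4. Smoothing.** Let a superscript $\vartheta$ denote space-time mollification at scale $\vartheta<t_1/2$, with a nonnegative kernel. Let $0\le\beta(t)\le1$ be smooth, equal to $0$ for $t\le t_1$ and to $1$ for $t\ge2t_1$. With $\bar S=\bar\sigma+\bar\Theta-u\otimes u$, put

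$$\tilde u=u+\beta(u^\vartheta-u),\qquad\tilde T=\tilde u\otimes\tilde u+(1-\beta)\bar S+\beta\bar S^\vartheta+\dot\beta\,\mathcal R(u^\vartheta-u).$$

This pair is smooth for $t>0$ and solves (1.1). Continuing the flow and the stress from time $t_1$ gives a state on $[0,1]$, with stress $\tilde\sigma$ and residual $\tilde R$.

As $\vartheta\to0$, we have $\tilde u\to u$ in $C_tL^2\cap L^2H^1$ on $[0,\frac32]$, with $D\tilde u$ bounded in $L^1L^\infty$. By Step 3, $\tilde\sigma\to\sigma$ in $C_tL^1$. In particular, $\sigma$ is continuous in $L^1$, as is $u\otimes u$. Therefore

$$\tilde T-\tilde\sigma=\Lambda^\vartheta+(1-\beta)\bar\Theta+\beta\bar\Theta^\vartheta+o(1)\quad\text{in }L^\infty(0,1;L^1).$$

Set $\Pi=\tilde R-\lambda_{\min}(\tilde R)I$, where $\lambda_{\min}$ is the least eigenvalue. This is a Lipschitz function of $\tilde R$, so it is a positive residual, and $N(\Pi)\le C_dN(\tilde R)$.

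The function $M\mapsto\operatorname{tr}M-d\lambda_{\min}(M)$ is Lipschitz and is at most $\operatorname{tr}M$ when $M\ge0$. Hence $r\le\lambda^\vartheta+C_d\varepsilon$ for small $\vartheta$. Mollify (5.3) in time and use the continuity of $\mathcal E$. This gives (5.1) with $C_{d,\gamma}\,\varepsilon$ in place of $\varepsilon$, which suffices. ∎

## 6. Proofs of the main results

By (4.1), the energy $\mathcal E^*$ of the solution in Proposition 4.1 can be made uniformly as close as we wish to

$$e(t)=\mathcal E(t)+\frac12r(t)+\frac\gamma2\int_0^tr.$$

**Proof of Theorem A.** Take the state of Proposition 5.1 with error $\varepsilon/4$. Apply Proposition 4.1 to the positive residual $\Pi+ctI$, with $c\ge0$ small. We obtain solutions on $[0,1]$ with energy excess at most $\varepsilon/2$.

The value $\int\operatorname{tr}\sigma^*(1)$ is arbitrarily close to $\int\operatorname{tr}\sigma(1)+r(1)+cd$. Varying $c$ therefore gives infinitely many solutions.

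The values at time $1$ are admissible, and $u^*(1)\in H^1\cap L^\infty$. Repeat the construction on $[i,i+1]$, $i\ge1$, with excess at most $2^{-i-1}\varepsilon$. On these intervals the products in (1.2) are integrable up to both endpoints. So the pieces join to a global weak solution satisfying (1.3). If $u_0\in H^1\cap L^\infty$, the same integrability holds on $[0,1]$. ∎

**Proof of Theorem B.** Fix admissible data and $\eta>0$, and take a state from Proposition 5.1. Choose $s\in(0,1)$ with $\gamma s\le\frac1{10}$ such that, on $[0,s]$,

$$|e(t)-\mathcal E(0)|\le\eta/10,\qquad r(t)+\|u(t)-u_0\|_2+\|\sigma(t)-\sigma_0\|_1\le\eta.$$

Let $0\le\phi\in C_c^\infty(0,s)$ have maximum $1$. Apply Proposition 4.1 to $\Pi+(2\eta/d)\phi I$. With a sufficiently small tolerance, the solution satisfies

$$\max_{[0,s]}\mathcal E^*\ge\mathcal E(0)+0.8\eta,\qquad\mathcal E^*(s)\le\mathcal E(0)+0.3\eta.$$

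Let $t_*\in(0,s)$ be a maximum point. By (4.1), $(u^*,\sigma^*)(t_*)$ is within $C\eta$ of the given data.

Since $u^*(s)\in H^1\cap L^\infty$, Theorem A provides infinitely many continuations from time $s$, with excess at most $\eta/2$. All of them satisfy $\mathcal E^*(t)\le\mathcal E^*(t_*)$ for $t\ge t_*$. Take $t_*$ as the initial time. ∎

**Proof of Corollary C.** Take the solutions of Theorem A with $\sigma_0=\int q\otimes q\,\psi_0\,dq$ or $\sigma_0=B_0B_0^T$, respectively. They have a measure-preserving flow $X$, and $A=\nabla u\circ X$ is locally square integrable in time for a.e. label $y$.

(a) Let $\psi(t,X_t(y),\cdot)$ be the law of the solution of

$$dq=(A(t,y)-\tfrac\gamma2I)\,q\,dt+\sqrt\gamma\,dW,$$

where $W$ is a Brownian motion and the initial law is $\psi_0(X_0(y),\cdot)$. The second moment solves (2.1), so it equals $\sigma\circ X$.

Since $\int|q|\psi\,dq\le(\operatorname{tr}\sigma)^{1/2}$, the drag term $\nabla u\,q\,\psi$ is integrable on bounded time intervals. Itô's formula, integrated in $y$, gives the Fokker–Planck equation in distributions.

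Let $\mathcal H(t,y)$ and $\mathcal I(t,y)$ be the entropy and Fisher information of this law relative to the standard Gaussian. The entropy balance for this linear equation (see, for example, [15]) is

$$\mathcal H(t)-\mathcal H(0)+\frac\gamma2\int_0^t\mathcal I=\int_0^tA:\Sigma=\frac12\operatorname{tr}\big(\Sigma(t)-\Sigma(0)\big)+\frac\gamma2\int_0^t(\operatorname{tr}\Sigma-d).$$

It is justified between positive times because the law is a Gaussian convolution of a linear image of the initial law. The entropy is continuous at $t=0$ by lower semicontinuity and Jensen's inequality.

Integrating in $y$ shows that the change in

$$\frac12\|u(t)\|_2^2+\int\mathcal H(t)\,dy+\int_0^t\Big(\nu\|\nabla u\|_2^2+\frac\gamma2\int\mathcal I\,dy\Big)$$

equals $\mathcal E(t)-\mathcal E(0)$, which is at most $\varepsilon$.

(b) Solve $\partial_t(B\circ X)=A\,(B\circ X)$ with datum $B_0$. Uniqueness for (2.1) gives $BB^T=\sigma$. Thus $B\circ X$ is continuous in time for a.e. label and has continuous $L^2$ norm, so $B\in C_tL^2$. The products $\nabla u\,B$ and $B\otimes u$ are integrable on bounded time intervals. The equation follows by changing variables, as for Lagrangian solutions in [11].

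It remains to check the divergence, on each unit interval in turn. For each state in the proof of Proposition 4.1, the corresponding field $B_q(t)$ is the $L^2$-limit, as $s\to0$, of the push-forwards of $B_0$ by the smooth volume-preserving flow from time $s$ to time $t$. Its columns are therefore divergence free. The fields $B_q(t)$ are bounded in $L^2$ and equal $B(t)$ outside sets of measure tending to zero. Hence the columns of $B(t)$ are divergence free. ∎
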